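\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\GG{{\mathbb G}}
\def\cO{{\mathcal O}}
\def\one{{\mathbf 1}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\begin{document}
\title[Zariski's problem in characteristic $p$]{Divisorial valuations and Zariski's Riemann--Roch problem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines how the Hilbert function of a divisorial valuation in dimension two can differ from a polynomial, and does the same for linear systems on a surface.

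Let $(R,\mathfrak m_R)$ be an excellent normal local domain of dimension two. Let $\nu$ be a valuation with value group $\ZZ$ dominating $R$, and put $I_n=\{f\in R\mid \nu(f)\ge n\}$. One calls $\nu$ divisorial if its residue field is transcendental over $R/\mathfrak m_R$, and algebraic otherwise. Sanyal \cite{Sa} asks for the form of $\ell_R(R/I_n)$ when $n$ is large. He shows that for algebraic $\nu$ it need not stay within a bounded distance of any quasi-polynomial.

The divisorial case is the local form of Zariski's Riemann--Roch problem. Zariski \cite{Z} proved that for an effective divisor $D$ on a nonsingular projective surface, $h^0(nD)$ is a polynomial plus a bounded function. He showed that the bounded function is eventually periodic if $D$ is not big, and asked whether this is always so. Cutkosky and Srinivas \cite{CS} proved periodicity in characteristic zero and over finite fields, both for $h^0(nD)$ and, when $R$ contains a field, for $\ell_R(R/I_n)$. They also found counterexamples in characteristic $p$. This left the problem of saying which bounded functions occur in characteristic $p$. We solve it, up to periodic functions.

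\begin{Definition}\label{def}
Let $p$ be a prime. A \emph{basic set} is the set of all $n\in\ZZ$ for which the two equations
\begin{equation}\label{basic}
n=a_0+\sum_{i=1}^d a_ix_i^2=b_0+\sum_{i=1}^d b_ix_i
\end{equation}
have a common solution $x_1,\dots,x_d\in\{1,q,q^2,\dots\}$. Here $d\ge0$, the rational numbers $a_i,b_i$, and the power $q>1$ of $p$ are fixed. A \emph{Frobenius set} is a finite union of basic sets.
\end{Definition}

Write $\one_Y$ for the indicator function of $Y$. The next three results are proved in Section \ref{main}.

\begin{Theorem}\label{local}
\begin{enumerate}[1.]
\item Suppose that $R/\mathfrak m_R$ has characteristic $p>0$ and that $\nu$ is divisorial. (The ring $R$ need not contain a field.) There are a quadratic polynomial $Q$, a periodic function $\omega$ and Frobenius sets $Y_1,\dots,Y_s$ such that
$$\ell_R(R/I_n)=Q(n)+\omega(n)-\sum_{j=1}^s\one_{Y_j}(n)\quad\text{for }n\gg0 .$$
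\item Let $k$ be an algebraically closed field of characteristic $p$ which is not algebraic over $\FF_p$. Every finite list of Frobenius sets occurs in this formula, with $\omega=0$, for a divisorial valuation on some complete normal $k$-algebra $R$ of dimension two with residue field $k$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{global}
Let $k$ be an algebraically closed field of characteristic $p>0$, and $D$ an effective divisor on a nonsingular projective surface over $k$. There are a polynomial $Q$ of degree at most two, a periodic function $\omega$ and Frobenius sets $Y_1,\dots,Y_s$ such that
$$h^0(nD)=Q(n)+\omega(n)+\sum_{j=1}^s\one_{Y_j}(n)\quad\text{for }n\gg0 .$$
If $k$ is not algebraic over $\FF_p$, then every finite list of Frobenius sets occurs, with $\omega=0$.
\end{Theorem}

\begin{Corollary}\label{cor}
In both problems the bounded term agrees with a periodic function for all but $O((\log x)^c)$ of the positive integers $n\le x$, for some $c$. Up to finitely many elements, the set of exceptions can be $\{p^m+p^{2m}\mid m\ge0\}$, but it cannot be $\{p^m+p^{4m}\mid m\ge0\}$.
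\end{Corollary}

These results rest on a theorem about algebraic groups, proved in Section \ref{groups}. A \emph{return set} over $k$ is a set $\{n\in\ZZ\mid ng\in V\}$, where $g$ is a point and $V$ is a closed subset of a commutative algebraic group over $k$.

\begin{Theorem}\label{return}
Let $k$ be algebraically closed of characteristic $p>0$. Every return set over $k$ is the union of a periodic set and a Frobenius set. If $k$ is not algebraic over $\FF_p$, then every such union is a return set in a product of copies of $\GG_m$ and elliptic curves.
\end{Theorem}

For tori, Derksen \cite{D} described return sets by sums of multiples of powers of $p$, and Lee and Nam \cite{LN} proved a converse for self-maps of tori. The closest earlier work is by Xie and Yang \cite{XY}. They showed that return sets are finite unions of progressions and sets of the form $\{c_0+\sum_{i,j}c_{ij}q^{2^jm_i}\}$, and they discovered that the numbers $p^m+p^{2m}$ arise from a torus times a supersingular abelian variety. By Corollary \ref{cor}, not every set of their form occurs. The two equations (\ref{basic}) single out exactly the unions that do.

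Our examples all contain a field, so the following remains open.

\begin{Question}
Does every list of Frobenius sets also occur in Theorem \ref{local} for a ring of mixed characteristic?
\end{Question}

We close with an outline of the proofs. The reduction to a cyclic subgroup of the Picard scheme of a nonreduced curve is due to Cutkosky and Srinivas, and we use Witt vectors to carry it out in mixed characteristic. The first half of Theorem \ref{return} comes, as does the result of \cite{XY}, from the Mordell--Lang theorems of Hrushovski and of Moosa and Scanlon. For the second half we combine a compactness argument with Artin's theorem on the independence of field homomorphisms. Finally, we write the equations of a return set into the gluing data of a line bundle on a nodal curve, and make that line bundle a conormal bundle in the resolution of a singularity.

\section{Notation}

We write $\NN=\{0,1,2,\dots\}$. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q>1$ is a power of $p$. The sets of powers of $q$ with exponent in $\NN$ and in $\ZZ$ are $q^\NN$ and $q^\ZZ$. A residue class is a coset of a nonzero subgroup of $\ZZ$, and a periodic set is a finite union of residue classes. A subset of $\ZZ$ is \emph{admissible} if it is the union of a periodic set and a Frobenius set. It is \emph{realizable} if it is a return set in a product of copies of $\GG_m$ and elliptic curves over $k$. On a scheme proper over a local ring, $h^i$ denotes the length of $H^i$.

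\section{Results for cyclic subgroups of algebraic groups}\label{groups}

We will make three kinds of \emph{substitution} in exponents $m_1,\dots,m_d\in\NN$:
$$m_i=c;\qquad m_i=m_j+c;\qquad m_i=r_i+em_i'\ \text{ for all }i.$$
Here $c,r_i\in\NN$ and $e\ge1$. With $x_i=q^{m_i}$, each substitution turns a basic set into a basic subset. The third replaces $q$ by $q^e$, so we may always enlarge $q$ at the cost of taking a finite union. Call a condition on $(m_i)$ \emph{eventually periodic} if, for some $c$ and $e\ge1$, it is unchanged when any $m_i\ge c$ is increased by $e$. The solutions of such a condition are parametrized by finitely many sequences of substitutions.

\begin{Lemma}\label{elem}
\begin{enumerate}[1.]
\item The intersection of a Frobenius set with a periodic set is a Frobenius set. So is its image under $n\mapsto r+en$, for $r\in\ZZ$ and $e\ge1$.
\item For $b_i\in\QQ$, the integers of the form $b_0+\sum b_ix_i$ with $x_i\in q^\NN$ form a Frobenius set.
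\item A Frobenius set has $O((\log x)^c)$ elements in $[-x,x]$, for some $c$.
\end{enumerate}
\end{Lemma}

\begin{proof}
1. The condition $b_0+\sum b_iq^{m_i}\in r+e\ZZ$ is eventually periodic, which gives the first claim. The image of a basic set is the intersection of another basic set with $r+e\ZZ$.

2. Add variables $y_i$ and the equation $n=b_0+\sum b_iq^{\epsilon_i}y_i^2$, and take the union over $\epsilon\in\{0,1\}^d$.

3. It suffices to count the $n=b_0+\sum b_iq^{m_i}$ with $|n|\le q^L$, when all $b_i\in\ZZ$. Choose $w$ with $q^w>1+\sum_{i\ge0}|b_i|$. One of the intervals $[u,u+w)$ with $u=L+jw$, $0\le j\le d$, contains no $m_i$. The terms with $m_i\ge u+w$ add up to a multiple of $q^{u+w}$ of absolute value less than $q^{u+w}$, hence to zero. This leaves $O(L^d)$ possibilities for $n$.
\end{proof}

\begin{Lemma}\label{sums}
Let $\lambda\in\CC$ with $|\lambda|>1$.
\begin{enumerate}[1.]
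\item For vectors $v_i$ in a complex vector space, the solutions $(m_i)\in\NN^d$ of $v_0+\sum\lambda^{m_i}v_i=0$ are parametrized by finitely many sequences of substitutions of the first two kinds.
\item If $\lambda$ and $\bar\lambda$ are multiplicatively independent and $c_i\in\CC$, then $c_0+\sum c_i\lambda^{m_i}$ takes only finitely many integer values.
\end{enumerate}
\end{Lemma}

\begin{proof}
1. A variable with $v_i=0$ is unconstrained. In a solution, the largest of the other variables is either bounded or within a bounded distance of a second one, since otherwise its term dominates. Substitute and use induction on $d$.

2. Suppose there is an infinite sequence of distinct integer values. After passing to a subsequence and collecting terms, we may assume that $d\ge1$, that $c_1,\dots,c_d\ne0$, and that all $m_i$ and all $|m_i-m_j|$ with $i\ne j$ tend to infinity. Subtracting the complex conjugate gives
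$$(c_0-\bar c_0)+\sum c_i\lambda^{m_i}-\sum\bar c_i\bar\lambda^{m_i}=0 .$$
Along a subsequence, $c_1\lambda^{m_1}$ lies in a fixed minimal vanishing subsum. The unit equation theorem \cite{ESS} says that in a vanishing sum of fixed length, with terms in a finitely generated subgroup of $\CC^\times$ and no proper vanishing subsum, the ratios of the terms take finitely many values. But each of $\lambda^{m_1}$, $\lambda^{m_1-m_j}$ ($j\neq1$) and $\lambda^{m_1}/\bar\lambda^{m_j}$ takes infinitely many values.
\end{proof}

We recall two theorems. Let $G$ be a semiabelian variety over $k$, let $V\subset G$ be closed, and let $\Gamma\subset G(k)$ be a finitely generated subgroup.

\begin{enumerate}[(A)]
\item (Hrushovski \cite{H}.) If $V$ is irreducible and $V\cap\Gamma$ is dense in $V$, then $V=c+h^{-1}(V_0)$. Here $c\in G(k)$, the map $h:G_1\to G_0$ is a homomorphism from a closed subgroup of $G$ to a semiabelian variety defined over a finite field, and $V_0\subset G_0$ is closed.
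\item (Moosa and Scanlon \cite{MS}.) Suppose that $G$ is defined over a finite field, with Frobenius endomorphism $F$, and that $F\Gamma\subset\Gamma$. Then $V\cap\Gamma$ is a finite union of sets
$$\Big\{\alpha_0+\sum_{i=1}^d F^{\delta_im_i}\alpha_i\ \Big|\ m_i\in\NN\Big\}+(H\cap\Gamma),$$
with $\alpha_i\in G(k)$, $\delta_i\ge1$, and $H$ a closed subgroup defined over a finite field.
\end{enumerate}

\begin{Proposition}\label{upper}
Every return set is admissible.
\end{Proposition}

\begin{proof}
Consider $\{n\mid ng\in V\}$ in a group $G$. By Lemma \ref{elem} we may treat each residue class modulo a given integer separately. This replaces $g$ by a multiple and $V$ by a translate. So we may assume that $G$ is smooth and connected. A power $p^r$ kills the unipotent part of $G$, and then $p^rG$ is semiabelian. So we may assume that $G$ is semiabelian.

Replace $V$ by an irreducible component of the closure of $V\cap\ZZ g$, and apply (A). The $n$ with $ng\in c+G_1$ form a single point or a residue class $r+e\ZZ$. In the second case, $(r+en)g\in V$ if and only if $n\,h(eg)\in V_0-h(rg-c)$. Thus we may assume that $G$ is defined over a finite field $\FF_{q^2}$. Let $F$ be its $q^2$-power Frobenius.

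Apply (B) to $\Gamma=\ZZ[F]g$. After enlarging $q$ and subdividing, all $\delta_i$ equal $1$ and $H$ is defined over $\FF_{q^2}$. The set in braces lies in $\Gamma$, so we may pass to $G/H$. We are left with the set of $n$ for which
\begin{equation}\label{orbit}
ng=\alpha_0+\sum F^{m_i}\alpha_i
\end{equation}
has a solution. This set is periodic if $g$ is torsion, so assume it is not.

By Weil's theorem, after enlarging $q$ again, $F$ is annihilated by a monic integer polynomial with simple roots, each equal to $q^2$ or of absolute value $q$. We may also arrange that a root $\lambda$ with $\lambda/q$ a root of unity equals $q$. The group $\Lambda=\ZZ[F]g+\sum\ZZ[F]\alpha_i$ is finitely generated. Let $e$ be the order of its torsion subgroup. Then (\ref{orbit}) holds if and only if it holds in both $\Lambda/e\Lambda$ and $\Lambda\otimes\CC$. For $n$ in a fixed class modulo $e$, the first condition is eventually periodic in the $m_i$. By substitution and Lemma \ref{elem}, it suffices to solve (\ref{orbit}) in $\Lambda\otimes\CC$.

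Decompose this space into eigenspaces of $F$, and let $g_\lambda$ be the components of $g$. In the quotient of the $\lambda$-eigenspace by $\CC g_\lambda$, equation (\ref{orbit}) does not involve $n$. By Lemma \ref{sums} we may substitute until all these equations hold identically. What remains is one equation
$$n=c_{0,\lambda}+\sum c_{i,\lambda}\lambda^{m_i}$$
for each $\lambda$ with $g_\lambda\ne0$, and there is at least one such $\lambda$.

If one of them is different from $q$ and $q^2$, then $\lambda$ and $\bar\lambda=q^2/\lambda$ are multiplicatively independent. By Lemma \ref{sums} there are then only finitely many $n$. Otherwise the relevant eigenspaces and projections are defined over $\QQ$, so the coefficients can be taken rational. We have either both equations (\ref{basic}) or one of them, and Lemma \ref{elem} covers the latter case.
\end{proof}

For the rest of this section, assume that $k$ contains an element $t$ transcendental over $\FF_p$. By taking products of groups, we see that realizable sets are closed under finite unions and intersections. They are also closed under preimage by $n\mapsto r+en$. Single points are realizable, using $t\in\GG_m(k)$. So are residue classes, because an ordinary elliptic curve has points of every order.

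Fix an elliptic curve $A$ over $\FF_p$ with trace of Frobenius zero. One exists for every $p$ by Deuring's theorem, and the square of its Frobenius is $-p$. Suppose that $q$ is a power of $p^2$. For $x\in q^\ZZ$, let $\rho_x$ be the automorphism $f\mapsto f^{x^2}$ of $k$. It fixes $\FF_{q^2}$, and for $x\in q^\NN$,
\begin{equation}\label{action}
\rho_x\text{ acts as }x^2\text{ on }\GG_m(k)\text{ and as }x\text{ on }A(k).
\end{equation}

A place $k\to\Omega\cup\{\infty\}$ induces a map $A(k)\to A(\Omega)$. Call two places \emph{equivalent} if one is the $p^u$-th power of the other for some $u\in\NN$.

\begin{Lemma}\label{places}
Let $\sigma_1,\dots,\sigma_s$ be pairwise inequivalent places of $k$ with values in an algebraically closed field $\Omega$, and let $e_i\in\ZZ$. Each of the following implies that all $e_i=0$.
\begin{enumerate}[1.]
\item $\prod\sigma_i(f)^{e_i}=1$ whenever all $\sigma_i(f)\in\Omega^\times$.
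\item $\sum e_i\sigma_i(P)=0$ for all $P\in A(k)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $O$ be the intersection of the valuation rings of the $\sigma_i$. Each of these rings is a localization of $O$, and each $\sigma_i$ has infinite image. Hence the homomorphisms $\sigma_i^{p^u}:O\to\Omega$ are distinct for distinct $(i,u)$. By Dedekind's lemma they are linearly independent. Artin's theorem \cite[VI, \S12]{La} says that algebraically dependent additive maps satisfy a nonzero additive polynomial. So the points $(\sigma_i(f))_i$, for $f\in O$, are Zariski dense in $\Omega^s$. This settles the first case.

The abscissa gives a finite map $A^s\to(\PP^1)^s$, so the points $(\sigma_i(P))_i$ are dense in $A^s$. This settles the second case.
\end{proof}

\begin{Proposition}\label{sandwich}
Let $T$ be the basic set (\ref{basic}), with $q$ a power of $p^2$, integer coefficients, and $a_0=b_0=0$. Let $\overline T\subset\ZZ$ be defined by the same equations with $x_i\in q^\ZZ$. There is a realizable set $Y$ with $T\subset Y\subset\overline T$.
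\end{Proposition}

\begin{proof}
Choose distinct monic irreducible polynomials $f_0,\dots,f_d$ over $\FF_p$, and put $g=(f_j(t))_j\in\GG_m^{d+1}$. Let $V$ be the closure of the set of points $(\prod_{i=1}^d f_j(t_i)^{a_i})_j$ of this torus, and let $Y_0$ be the return set. Taking $t_i=t^{x_i^2}$ shows that $T\subset Y_0$. We have $\dim V\le d$, while each nonzero multiple of $g$ generates a dense subgroup. So $Y_0$ contains no residue class, and it is a Frobenius set by Proposition \ref{upper}. In particular, every $n\in Y_0$ satisfies an equation
\begin{equation}\label{sparse}
mn=\sum_j c_jy_j^2,\qquad y_j\in q^\NN,
\end{equation}
where $m>0$ and the integer tuple $(m,c_1,c_2,\dots)$ comes from a finite list.

Let $\Phi$ be a finite subset of the disjoint union of $k$ and $A(k)$. Let $B_\Phi$ be the closure of $\{(\rho_x(f))_{f\in\Phi}\mid x\in q^\NN\}$ in the corresponding product of copies of $\PP^1$ and $A$. Let $Y_\Phi$ be the set of $n$ for which there are $\beta_1,\dots,\beta_d\in B_\Phi$ such that
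\begin{enumerate}[(i)]
\item $nP=\sum b_i\beta_i(P)$ for each $P\in\Phi\cap A(k)$;
\item for each $f\in\Phi\cap k^\times$, either some $\beta_i(f)\in\{0,\infty\}$, or $f^n=\prod\beta_i(f)^{a_i}$.
\end{enumerate}
These are closed conditions on the points $nP$, $f^n$ and $\beta_i$. Since $B_\Phi$ is complete, $Y_\Phi$ is realizable. It contains $T$ by (\ref{action}). It suffices to show that $Y_0\cap Y_\Phi\subset\overline T$ for some $\Phi$.

Suppose instead that each $Y_0\cap Y_\Phi$ contains some $n_\Phi\notin\overline T$. Take an ultrafilter on the set of all $\Phi$ which contains $\{\Phi\mid f\in\Phi\}$ for every $f$. Denote ultrapowers by a star, and put $\Omega=k^*$, an algebraically closed field. The class $n\in\ZZ^*$ of $(n_\Phi)$ satisfies (\ref{sparse}) with $y_j\in(q^\NN)^*$ and ordinary integers $m,c_j$. For $y\in(q^\ZZ)^*$ we have an embedding $\rho_y:k\to\Omega$, which determines $y$ through its value at $t$.

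The points $\beta_i$ chosen for the $n_\Phi$ define maps $\tau_i:k\to\PP^1(\Omega)$ and $\tau_i:A(k)\to A(\Omega)$. These satisfy every closed condition on finitely many values that is satisfied by all $\rho_x$, $x\in q^\NN$. So $\tau_i$ respects inverses, respects sums and products of elements with finite images, fixes $\FF_{q^2}$, and commutes with the Weierstrass coordinates of $A$. Thus $\tau_i$ is a place, acting on $A(k)$ in the induced way. By (i), (ii), (\ref{action}) and (\ref{sparse}),
\begin{equation}\label{two}
\sum_jc_j\rho_{y_j^2}(P)=m\sum_ib_i\tau_i(P),\qquad
\prod_j\rho_{y_j}(f)^{c_j}=\prod_i\tau_i(f)^{ma_i}
\end{equation}
for all $P\in A(k)$ and all $f$ with every $\tau_i(f)\in\Omega^\times$.

Sort the places $\tau_i$, $\rho_{y_j}$, $\rho_{y_j^2}$ into equivalence classes. Let $F$ be the $q^2$-power map of $\Omega$. All these places fix $\FF_{q^2}$, so each class has a member $\sigma$ such that every member is $F^u\sigma$ for a unique $u\in\NN$. Put $z_\sigma=z$ if $\sigma=\rho_z$ for some $z\in(q^\ZZ)^*$, and $z_\sigma=1$ otherwise. Give $F^u\sigma$ the weight $q^uz_\sigma$. A member of the form $\rho_y$ then has weight $y$. Let $x_i$ be the weight of $\tau_i$.

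Now $F^u$ acts as $q^u$ on $A(\Omega)$ and as $q^{2u}$ on $\Omega^\times$. Rewrite (\ref{two}) in terms of the places $\sigma$. By Lemma \ref{places}, each $\sigma$ has the same total coefficient on the two sides of each equation. Multiply these equalities by $z_\sigma$ for the first equation and by $z_\sigma^2$ for the second, and sum over $\sigma$. We obtain
$$\sum c_jy_j^2=m\sum b_ix_i,\qquad \sum c_jy_j^2=m\sum a_ix_i^2 .$$
Hence $n=\sum a_ix_i^2=\sum b_ix_i$ with $x_i\in(q^\ZZ)^*$. So $n_\Phi\in\overline T$ for some $\Phi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{return}]
By Proposition \ref{upper}, it remains to show that a basic set $T$ is realizable. We use induction on $d$, the case $d=0$ being clear. We may assume that $q$ is a power of $p^2$. Taking a preimage under $n\mapsto en$, we may also assume that the coefficients are integers. Choose $w$ with $q^w>\sum_{i\ge0}(|a_i|+|b_i|)$, and put $L=(d+1)w$.

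The elements of $T$ represented with some $x_i<q^L$ form a realizable set, by induction. Let $T_L$ consist of those represented with all $x_i\ge q^L$. It suffices to find a realizable set between $T_L$ and $T$. If $T_L$ is nonempty, then $a_0\equiv b_0\pmod{q^L}$, so $a_0=b_0$. After a translation both are zero. With $Y$ as in Proposition \ref{sandwich}, we have $T_L\subset Y\cap q^{2L}\ZZ$.

Conversely, let $n\in Y\cap q^{2L}\ZZ$. Write $n=\sum a_iq^{2m_i}=\sum b_iq^{m_i}$ with $m_i\in\ZZ$. Some interval $[u,u+w)$ with $u\in\{0,w,\dots,dw\}$ contains no $m_i$. The sum of the $b_iq^{m_i}$ with $m_i<u$ is an integer multiple of $q^{u+w}$ and is smaller than $q^{u+w}$ in absolute value, so it vanishes. The same argument with $q^{2(u+w)}$ shows that the corresponding sum of the $a_iq^{2m_i}$ vanishes. We may therefore add one large integer to all the $m_i<u$ without changing either equation. Hence $n\in T$.
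\end{proof}

\section{Main Results}\label{main}

\begin{Lemma}\label{curve}
Let $Z$ be a one dimensional projective scheme over an Artin local ring of residue characteristic $p$. Let $L$ and $M$ be line bundles on $Z$, with $M$ of degree zero on each component. Then $h^1(Z,L\otimes M^n)$ is a periodic function of $n$ plus a finite sum of indicator functions of Frobenius sets.
\end{Lemma}

\begin{proof}
The base is finite over a truncated Cohen ring with the same residue field. After a flat base change which preserves lengths, $Z$ is projective over the truncated Witt ring $W=W_r(k)$, with $k$ algebraically closed. Put $Z_0=Z\otimes k$. The group $J=\operatorname{Pic}^0(Z_0)$ is smooth of finite type and contains the class $g$ of $M|_{Z_0}$. A universal line bundle exists \'etale locally on $J$ \cite[Chapters 8 and 9]{BLR}.

On a $W$-scheme $Y$, the $p^r$-th power of a function depends only on its class modulo $p$. Applying this to transition functions gives a functorial homomorphism $\theta:\operatorname{Pic}(Y\otimes k)\to\operatorname{Pic}(Y)$. For $Y=Z$ we have $\theta(g)=M^{p^r}$.

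We claim that $u\mapsto h^1(Z,L\otimes\theta(u))$ is upper semicontinuous on $J(k)$. It suffices to check this on an affine $U=\operatorname{Spec}B$, \'etale over $J$, which carries a universal bundle $\mathcal P$. Lift $B$ to a smooth $W$-algebra $\widetilde B$. The finite $\widetilde B$-module $H^1(Z\otimes\widetilde B,L\otimes\theta(\mathcal P))$ commutes with base change, because $Z$ is covered by two affine open sets. Present it by a matrix $\Psi$.

By smoothness, $\widetilde B\to B$ lifts to a $W$-algebra map $\widetilde B\to W_r(B)$. So $\Psi$ defines a homomorphism $W_r^a\to W_r^b$ of group schemes over $U$. At $u\in U(k)$, its cokernel on $k$-points is $H^1(Z,L\otimes\theta(u))$. The Smith normal form shows that the length of this cokernel is $r(b-a)$ plus the dimension of the kernel. The fibre dimension of a group scheme is upper semicontinuous, which proves the claim.

Apply the claim to $L\otimes M^i$ for $0\le i<p^r$, and use Proposition \ref{upper}. It follows that $h(n)=h^1(Z,L\otimes M^n)$ is bounded, and that each set $\{n\mid h(n)\ge j\}$ is a union $A_j\cup Y_j$ of a periodic set and a Frobenius set. Then $h=\sum_{j\ge1}(\one_{A_j}+\one_{Y_j\setminus A_j})$, and Lemma \ref{elem} applies.
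\end{proof}

\begin{Lemma}\label{cycle}
Let $X$ be a resolution of $\operatorname{Spec}R$ or a nonsingular projective surface. Let $P$ be a nef divisor, with $P^2>0$ in the second case, and let $G$ be any divisor. There is an effective divisor $Z$, supported on the complete curves $\Gamma$ with $P\cdot\Gamma=0$, such that for $i\ge1$ and $m\gg0$ restriction gives
$$H^i(X,\cO_X(G+mP))\cong H^i(Z,\cO_Z(G+mP)).$$
\end{Lemma}

\begin{proof}
These curves are finite in number and have negative definite intersection matrix. So they support an effective $Z_1$ with $Z_1\cdot\Gamma<0$ for each of them. The divisor $H=aP-Z_1$ is ample for large $a$. In the local case this holds because it is positive on every exceptional curve. In the projective case, write a multiple of $P$ as an ample divisor plus an effective one and use Nakai's criterion.

Fujita's vanishing theorem holds over any Noetherian ring \cite[Theorem 1.5]{K}. It gives $j$ such that $G+jH+N$ has no higher cohomology for any nef $N$. Take $Z=jZ_1$, and note that $G+mP-Z=G+jH+(m-ja)P$.
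\end{proof}

Let $\nu$ be divisorial. Choose a resolution $X\to\operatorname{Spec}R$ on which $\nu$ is the order along an exceptional curve $E$; see \cite{L2} for existence and \cite{L1} for intersection theory. By negative definiteness, there is a unique exceptional $\QQ$-divisor $\Delta$ which has coefficient $1$ along $E$ and is orthogonal to the other exceptional curves. We have $\Delta\cdot E=\Delta^2<0$. So $-\Delta$ is nef, and hence $\Delta$ is effective. Put $D_n=\lceil n\Delta\rceil$. The following formula is as in \cite{CS}.

\begin{Lemma}\label{length}
We have $\ell_R(R/I_n)=Q(n)+\omega(n)-h^1(X,\cO_X(-D_n))$, where $Q$ is quadratic and $\omega$ is periodic. If $\Delta$ is integral, we may take $\omega=0$.
\end{Lemma}

\begin{proof}
Let $0\ne f\in I_n$, and let $D_f$ be the exceptional part of its divisor, so that $-D_f$ is nef. Write $D_f-n\Delta=B_+-B_-$ with $B_\pm$ effective and without common components. Since $E$ is not a component of $B_-$, we get $(B_+-B_-)\cdot B_-\le0$. So $B_-^2\ge0$ and $B_-=0$. Therefore $I_n=H^0(X,\cO_X(-D_n))$, and the cohomology sequence gives
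$$\ell_R(R/I_n)=\chi(\cO_{D_n})+h^1(X,\cO_X)-h^1(X,\cO_X(-D_n)).$$
The function $\chi(\cO_D)+D^2/2$ is linear in $D$. The divisor $D_n-n\Delta$ is periodic in $n$ and orthogonal to $\Delta$. The formula follows.
\end{proof}

In the next two statements, $k$ is not algebraic over $\FF_p$, and $t\in k$ is transcendental.

\begin{Lemma}\label{gadget}
Let $Y$ be realizable. There are a connected projective nodal curve $C$ over $k$, with nonsingular components, and line bundles $N$ and $M$ on $C$ with the following properties.
\begin{enumerate}[1.]
\item $M$ has degree zero on every component, and $H^0(C,M^n)=0$ for $n\neq0$.
\item $N$ has nonnegative degree on every component and positive degree on at least one. The components of degree zero are rational and pairwise disjoint.
\item $h^1(C,N\otimes M^n)=\one_Y(n)$ for all $n$.
\item $H^1(C,N^j\otimes M^n)=0$ for all $n$ and all $j\ge2$.
\end{enumerate}
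\end{Lemma}

\begin{proof}
\emph{Equations for $Y$.} Write $Y=\{n\mid ng\in V\}$ in a product $G$ of copies of $\GG_m$ and elliptic curves. Let $A$ be any elliptic factor and $g_A$ the component of $g$ in it. The group $A(k)/\ZZ g_A$ is infinite. So there are functions $\varphi,\varphi'$ of degree two on $A$, without zeros or poles in $\ZZ g_A$, whose divisors of zeros have different sums in $A$. Two distinct points in a fibre of $\varphi$ add up to the first sum, and likewise for $\varphi'$. Hence $(\varphi,\varphi')$ is injective.

These functions and the coordinates of the factors $\GG_m$ give a finite injective map from an open set $U\supset\ZZ g$ to a torus. So $V\cap U$ is defined by polynomials in them. Thus $Y$ is the set of common zeros of functions $\Theta_1,\dots,\Theta_r$, with $r\ge1$, each a sum of terms
\begin{equation}\label{term}
\theta(n)=c\,\gamma^n\prod_l\varphi_l(ng_l),\qquad c,\gamma\in k^\times .
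\end{equation}
Here $\varphi_l$ is a function of degree two on an elliptic curve, without zeros or poles in $\ZZ g_l$. Add the four terms $1,-1,t^n,-t^n$ to each $\Theta_v$, and let $\delta\ge4$ be the total number of terms.

\emph{A link for each factor.} Consider a factor $\varphi(ng_A)$, where $\varphi$ has zeros $z_1,z_2$ and poles $w_1,w_2$ on $A$. Put $b=z_1-w_1=w_2-z_2\ne0$. Glue two copies of $A$ at their points $b$. Call the origin of the first copy the entry, and the origin of the second the exit. Let $N$ be the line bundle of the point $-w_1$ on the first copy and of the point $-z_2$ on the second, glued in any way.

For $u\in A$, put $\mathcal P_u=\cO_A((u)-(0))$ on both copies, glued by the identity. Trivialize its fibres at the entry and the exit by the same vector. On the two copies, $N\otimes\mathcal P_u$ has sections $s_1,s_2$, unique up to scalars, which vanish at $u-w_1$ and $u-z_2$. If $u$ is not a zero or pole of $\varphi$, neither vanishes at $0$ or $b$. A section over the link then satisfies
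$$\frac{\text{value at the exit}}{\text{value at the entry}}=\frac{s_2(0)\,s_1(b)}{s_2(b)\,s_1(0)} .$$
Using the Poincar\'e bundle, the right side is a rational function of $u$ with divisor $(z_2)+(z_1)-(w_2)-(w_1)$. So it is a constant multiple of $\varphi(u)$. We take $M=\mathcal P_{g_A}$ on the link, so that $M^n=\mathcal P_{ng_A}$.

\emph{The curve.} Take copies $C_1,\dots,C_r,C_\infty$ of $\PP^1$. Let $M$ be trivial on all of them. Let $N$ be trivial on $C_1,\dots,C_r$ and equal to $\cO(\delta-2)$ on $C_\infty$. For each term $\theta$ of $\Theta_v$, join $C_v$ to $C_\infty$ by the chain of links of its factors, gluing each exit to the next entry. If there are no factors, join them by a single node. Use distinct points for distinct terms.

The values of sections of $\cO(\delta-2)$ at the $\delta$ nodes on $C_\infty$ form a hyperplane. Its equation has no zero coefficient, so in suitable trivializations it says that the values add up to zero. At the last node of the chain of $\theta$, choose the gluing constants of $N$ and $M$ so that the section of $N\otimes M^n$ equal to $1$ on $C_v$ arrives with value $\theta(n)$. This is possible by (\ref{term}).

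Let $T_v$ be the tree consisting of $C_v$ and its chains. For $j\ge1$, the bundle $N^j\otimes M^n$ has no $H^1$ on any component of $T_v$. On each elliptic component it is generated by sections at the nodes. Hence it has no $H^1$ on $T_v$. So $H^1(C,N^j\otimes M^n)$ is the cokernel of
$$H^0(C_\infty,\cO(j(\delta-2)))\oplus\bigoplus_vH^0(T_v,N^j\otimes M^n)\longrightarrow k^\delta .$$
For $j\ge2$ the first summand surjects, which gives 4. For $j=1$ each $H^0(T_v,N\otimes M^n)$ is a line, and the cokernel is that of the map $k^r\to k$ with matrix $(\Theta_1(n),\dots,\Theta_r(n))$. This gives 3.

Property 2 is clear. A nonzero section of $M^n$ would vanish nowhere. For $n\ne0$ this is impossible, because $M^n$ has monodromy $t^{\pm n}$ around the loop formed by the terms $1$ and $t^n$. This gives 1.
\end{proof}

\begin{Proposition}\label{surface}
Let $C$ be a nonempty disjoint union of finitely many curves as in Lemma \ref{gadget}, with their bundles $N$ and $M$. There is a complete normal two dimensional local $k$-algebra $R$, with residue field $k$, having a resolution $X$ with exceptional curve $C\cup E$, where $E\cong\PP^1$. It can be chosen so that, for some integer $a>0$,
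$$\cO_X(-C)|_C\cong N,\qquad \cO_X(-E-aC)|_C\cong M .$$
\end{Proposition}

\begin{proof}
For large $a$, the bundle $N^a\otimes M^{-1}$ has a section whose divisor $B$ consists of distinct nonsingular points of $C$. To see this, choose nonzero constants on the components of degree zero and nonzero values at the remaining nodes, and take general extensions to the other components. Attach $E=\PP^1$ to $C$ transversally at the points of $B$. The resulting nodal curve $\Sigma$ is connected.

Every line bundle on $\Sigma$ is the conormal bundle of $\Sigma$ in some regular formal surface $\mathfrak X$ supported on $\Sigma$. Indeed, a projective nodal curve lies on a nonsingular surface \cite{AK}, and we start with the completion of that surface. Given a nonsingular point $P\in\Sigma$, choose a small affine neighbourhood $U$ in which $P$ is the divisor of a function $z$. Since $U$ is smooth and affine, we may assume that its formal neighbourhood is $U\times\operatorname{Spf}k[[y]]$. Reglue it to $\mathfrak X\setminus\{P\}$ by $y\mapsto z^{\pm1}y$. This twists the conormal bundle by either of $\cO_\Sigma(\pm P)$, and such bundles generate $\operatorname{Pic}\Sigma$.

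Choose the conormal bundle to be $N(-B)$ on $C$ and of large degree on $E$. Then $\cO(-C)|_C\cong N$. For $\Delta=E+aC$ we get $\cO(-\Delta)|_C\cong N^a(-B)\cong M$ and $\Delta\cdot E<0$. Thus $\Delta$ has full support, meets every component nonpositively, and meets one negatively. Since $\Sigma$ is connected, its intersection matrix is negative definite. Choose an effective cycle $Z$ such that $\mathcal I=\cO(-Z)$ is ample on $\Sigma$.

For large $j$, the sheaf $\mathcal I^j|_Z$ is generated by two sections, and $H^1(Z,\mathcal I^i|_Z)=0$ for all $i\ge j$. So these sections lift to global functions $u,v$ which generate $\mathcal I^j$. They make $\mathfrak X$ proper and adic over $\operatorname{Spf}k[[u,v]]$, with the ample line bundle $\mathcal I$. By Grothendieck's algebraization theorem \cite[5.4.5]{EGA}, $\mathfrak X$ is the completion of a projective $k[[u,v]]$-scheme $X$. This scheme is regular and connected, of dimension two.

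The ring $R=H^0(X,\cO_X)$ is a normal domain, finite over $k[[u,v]]$. So it is complete and local with residue field $k$. If $\dim R\le1$, then $(u,v)R$ would be principal, and $\mathcal I^j$ would be trivial rather than ample. Hence $\dim R=2$, and $X\to\operatorname{Spec}R$ is a resolution.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{local}]
1. Choose $e\ge1$ with $e\Delta$ integral, so that $D_{r+em}=D_r+me\Delta$. For $0\le r<e$, apply Lemma \ref{cycle} with $G=-D_r$ and $P=-e\Delta$, and then Lemma \ref{curve}. Together with Lemma \ref{elem}, this shows that for large $n$, $h^1(X,\cO_X(-D_n))$ is a periodic function plus a sum of indicator functions of Frobenius sets. Now use Lemma \ref{length}.

2. We may assume that $s\ge1$, since the empty set is a Frobenius set. Each $Y_j$ is realizable by Theorem \ref{return}. Let $C$ be the disjoint union of the curves which Lemma \ref{gadget} gives for $Y_1,\dots,Y_s$. Take $R$, $X$ and $E$ from Proposition \ref{surface}, and let $\nu$ be the order along $E$. The divisor $\Delta$ of Lemma \ref{length} is then $E+aC$, which is integral.

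Let $Z$ be given by Lemma \ref{cycle} for $P=-\Delta$ and $G=0$, and choose $i\ge2$ with $Z\le iC$. Restriction from $X$ to $iC$, and from $iC$ to $Z$, is surjective on $H^1$. So for large $n$,
$$h^1(X,\cO_X(-n\Delta))=h^1(iC,\cO_{iC}(-n\Delta)).$$
The last sheaf has a filtration with successive quotients $M^n$, $N\otimes M^n,\dots,N^{i-1}\otimes M^n$. The first has no sections, and those after the second have no $H^1$. Therefore
$$h^1(X,\cO_X(-n\Delta))=h^1(C,M^n)+h^1(C,N\otimes M^n)=-\chi(\cO_C)+\sum_j\one_{Y_j}(n).$$
Lemma \ref{length} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
If $D$ is not big, the formula holds with $s=0$ by \cite{Z}. Otherwise let $D=P+N$ be the Zariski decomposition, so that $P^2>0$. Put $L_n=nD-\lceil nN\rceil$. Then $h^0(nD)=h^0(L_n)$, and $L_n-nP$ is periodic and orthogonal to $P$. By Riemann--Roch, $\chi(L_n)$ is a quadratic polynomial plus a periodic function. Apply Lemmas \ref{cycle} and \ref{curve} on each residue class modulo a denominator of $P$. For large $n$ we find that $h^2(L_n)=0$, and that $h^1(L_n)$ is a periodic function plus a sum of indicator functions of Frobenius sets. This proves the formula.

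For the converse, take $R$, $X$ and $E$ as in the proof of part 2 of Theorem \ref{local}. A complete isolated singularity over a field is algebraizable \cite[Theorem 3.8]{Ar}. So $R$ is the completed local ring of a normal projective surface $S_0$ at a point $x$. The resolution $X$ is the blowup of an $\mathfrak m_R$-primary ideal, and therefore descends to $S_0$. Resolving the other singular points gives $\pi:S\to S_0$, with $S$ nonsingular and projective and $E\subset S$.

Let $H$ be a very ample divisor through $x$. Then $D=\pi^*H-E$ is effective. The space $H^0(S_0,nH)$ surjects onto $R/\mathfrak m_R^n$, and hence onto $R/I_n$. So
$$h^0(S,nD)=h^0(S_0,nH)-\ell_R(R/I_n),$$
and the first term on the right is a polynomial for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the two theorems, the possible sets of exceptions are, up to finitely many elements, exactly the sets of positive elements of Frobenius sets. The estimate is Lemma \ref{elem}.

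For $\epsilon\in\{0,1\}$, the equations $n=p^\epsilon u^2+v^2=v+w$ with $u,v,w\in\{p,p^2,\dots\}$ define a basic set. A sum of two powers of $p$ determines its summands, and $v\ne v^2$. So $v=p^\epsilon u^2$ and $w=v^2$. The union of these two basic sets is $\{p^m+p^{2m}\mid m\ge2\}$.

Now suppose that a basic set contains $p^m+p^{4m}$ for infinitely many $m$. Pass to a subsequence and, by substitution, to a basic subset. We may then assume that the $x_i$ in (\ref{basic}) tend to infinity and that their ratios tend to $0$ or $\infty$. Compare terms from the largest down. Exactly two of the $b_ix_i$ are nonzero, and they equal $p^m$ and $p^{4m}$. The same holds for the $a_ix_i^2$, and $a_0=b_0=0$.

The four variables involved have orders of magnitude $p^m$, $p^{4m}$, $p^{m/2}$ and $p^{2m}$, so they are distinct. Multiply the first by $q^2$ and the third by $q$. This shows that the set also contains $q^2p^m+p^{4m}$ for infinitely many $m$. For large $m$, these numbers are not of the form $p^{m'}+p^{4m'}$.
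\end{proof}

\end{document}
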